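\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\ii{\mathrm{i}}
\def\la{\lambda}
\def\om{\omega}

\begin{document}
\title{Maximal growth rates for the Rayleigh equation; the sharp form of H{\o}iland's inequality and the most unstable flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
H{\o}iland proved in 1953 that an unstable mode of an inviscid shear flow $U(y)$ grows at a rate not exceeding $\frac12\sup|U'|$. We find the best constant in this inequality. It equals $0.3098\ldots$, the number known from the Eady model of baroclinic instability. For monotone flows the best constant is approximately $0.2012$, and it is attained only by Rayleigh's piecewise linear shear layer. In both problems we describe all cases of equality; the vorticity of an optimal flow takes only its two extreme values. As a consequence, the Eady growth rate is an upper bound for quasi-geostrophic baroclinic instability of every vertical wind profile in a uniformly stratified layer on the $f$-plane.
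\end{abstract}

\noindent MSC-classes: 76E05, 34L15, 49R05, 76E20

\section{Introduction}

The rate at which small disturbances of a shear flow grow sets the time scale for the breakdown of mixing layers, jets, and atmospheric currents. This rate has the dimension of vorticity. It is therefore natural to ask how large it can be when only a bound on the vorticity is known, and which flows are the most unstable.

For an inviscid incompressible parallel flow with velocity profile $U(y)$, a wave with wave number $k>0$ and phase speed $c$ is governed by the Rayleigh equation $(U-c)(\phi''-k^2\phi)=U''\phi$, see \cite{DH66,DR04}. We allow $U$ to be any real Lipschitz function and write the equation as
\begin{equation}\label{e Ray}
p=(U-c)\phi'-U'\phi,\qquad p'=k^2(U-c)\phi,\qquad y\in I,
\end{equation}
with locally absolutely continuous $\phi$ and $p$. The domain $I$ is either a circle (the periodic problem) or an interval. Each end of an interval carries one of the following conditions:
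\begin{itemize}
\item[(W)] the end is finite and $\phi=0$ there (a rigid wall);
\item[(L)] the end is finite and $p=0$ there (a lid in the quasi-geostrophic model);
\item[(D)] the end is infinite and $\phi,\phi'$ are square integrable near it.
\end{itemize}
A nonzero solution with $\im c>0$ is called an \emph{unstable mode}. Its \emph{growth rate} is $k\im c$.

\emph{We study the following optimization problem:}
\begin{equation}\label{e opt}
\text{maximize } k\im c \text{ over all unstable modes of all profiles with } |U'|\le M .
\end{equation}
We also solve it for mixing layers, that is, under the constraint $0\le U'\le M$.

The classical upper bound for (\ref{e opt}) is the inequality of H{\o}iland \cite{H53},
\begin{equation}\label{e Hoi}
k\im c\le\tfrac12\|U'\|_\infty .
\end{equation}
Howard \cite{H61} gave a short proof and an extension to stratified fluids. For the quasi-geostrophic analogue see \cite[Ch.~7]{P87}. Later estimates, such as those of \cite{C72,BSK95,S06}, involve further data: $U''$, the width of the channel, or the range of $U$. A recent extension to inclined stratified shear \cite{TFW25} again reduces to (\ref{e Hoi}) without stratification, and its authors observe that the computed rates for a jet are about $2.4$ times smaller than the bound. Standard examples show a similar gap. The ratio $k\im c/\|U'\|_\infty$ reaches about $0.190$ for $U=\tanh y$ \cite{M64} and about $0.201$ for Rayleigh's piecewise linear layer \cite{R80}. For constant shear between two lids, Eady \cite{E49} found the value $0.3098$. His formula is widely used as an approximation for other wind profiles \cite{LF80,HV90}. To our knowledge, the best constant in (\ref{e Hoi}) has not been determined, and no universal constant below $1/2$ has been proved.

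The main results are stated in Section \ref{s main}. They show that \emph{the examples of Eady and Rayleigh are exact maximizers}, the first among all profiles and the second among monotone profiles without lids. The Eady constant remains sharp for flows between rigid walls.

Section \ref{s norm} reduces the problem to a Riccati equation on the Riemann sphere, in which $U'$ acts as a bounded control. In Section \ref{s Eady} we construct a family of regions that no admissible control can leave. In Section \ref{s mono} we treat monotone profiles by means of a Hermitian form that increases along solutions. Riccati equations on the sphere were used as control systems for the optimization of resonances in \cite{KKV20}. The device of locating the switches of an optimal coefficient by the phase of the mode also belongs to that subject, see \cite{HS86,K13}.

\textbf{Notation.} $\widehat\C=\C\cup\{\infty\}$. For $\Omega\subset\widehat\C$ we put $-\Omega=\{-q:q\in\Omega\}$. The letter $x$ stands for a \emph{value} of the normalized profile $U$.

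\section{Optimal profiles and main results}\label{s main}

For $x\ge0$, put
\[
E(x)=2x\coth 2x-1-x^2=(\coth x-x)(x-\tanh x).
\]
The expansion
\begin{equation}\label{e pf}
x\coth x=1+\sum_{n\ge1}\frac{2x^2}{x^2+\pi^2n^2}
\end{equation}
shows that $E$ is a strictly concave function of $x^2$. Also $E(x)\sim x^2/3$ as $x\to0$, and $E\to-\infty$ as $x\to\infty$. So $E$ has a unique maximum point $x_E>0$. The function $e^{-4x}-(1-2x)^2$ also has a unique maximum point $x_R$ on $[0,\infty)$, namely the positive root of $e^{-4x}=1-2x$. Define positive constants $\sigma_E$ and $\sigma_R$ by
\[
\sigma_E^2=E(x_E),\qquad 4\sigma_R^2=e^{-4x_R}-(1-2x_R)^2 .
\]
Numerically, $x_E\approx0.8031$, $\sigma_E\approx0.3098$, $x_R\approx0.3984$, and $\sigma_R\approx0.2012$. The only numerical fact used in the proofs is $\sigma_E^2\ge E(0.8)>0.09>1/12$.

\begin{defn}
Let $M,L>0$. A profile $U$ is a \emph{zigzag of step $L$} if $I$ is divided into consecutive intervals of length $L$ on which $U'$ equals $M$ and $-M$ alternately (a single interval is allowed). It is a \emph{Rayleigh layer of width $L$} if $I=\R$, $U'$ is a nonzero constant on an interval of length $L$, and $U'=0$ elsewhere.
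\end{defn}

\begin{thm}\label{t E}
(i) For each of the above boundary conditions, every unstable mode satisfies
\begin{equation}\label{e main}
k\im c\le\sigma_E\|U'\|_\infty .
\end{equation}
(ii) A mode with wave number $k$ giving equality exists if and only if $I$ is a circle or a bounded interval with two lids, and $U$ is a zigzag of step $2x_E/k$.\\
(iii) If $I$ is a bounded interval with two walls, or $I=\R$, then $\sigma_E$ cannot be replaced in (\ref{e main}) by a smaller number, even for smooth profiles.
\end{thm}

\begin{thm}\label{t R}
Let $U$ be monotone on an interval $I$, each end of which is of type (W) or (D). Then every unstable mode satisfies
\[
k\im c\le\sigma_R\|U'\|_\infty .
\]
A mode with wave number $k$ giving equality exists if and only if $U$ is a Rayleigh layer of width $2x_R/k$.
\end{thm}

The proofs occupy Sections \ref{s Eady} and \ref{s mono}.

Consider now a quasi-geostrophic Boussinesq flow $U(z)$ between two horizontal lids, with constant Coriolis parameter $f>0$ and constant buoyancy frequency $N$. A wave with horizontal wave vector $(k_1,k_2)$ solves (\ref{e Ray}) in the variable $z$, with $k=(N/f)(k_1^2+k_2^2)^{1/2}$ and with condition (L) at both ends, see \cite[Ch.~7]{P87}. Its growth rate is $|k_1|\im c\le(f/N)k\im c$. Theorem \ref{t E} therefore gives the following.

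\begin{cor}\label{c QG}
For every Lipschitz wind profile $U(z)$, the growth rate of every such wave is at most $\sigma_E\,(f/N)\,\|U'\|_\infty$. Among monotone profiles, only those of constant shear attain this bound.
\end{cor}

\begin{rem}
(1) Both theorems bound three-dimensional modes as well. By Squire's transformation \cite{DR04}, these solve (\ref{e Ray}) with $k$ equal to the length of the wave vector.

(2) The $\beta$-effect, a variable $N$, and the Taylor--Goldstein equation are not covered by our results.
\end{rem}

\section{The normalized problem and its Riccati equation}\label{s norm}

Let $\sigma$ be $\sigma_E$ or $\sigma_R$, and suppose that an unstable mode has $k\im c\ge\sigma\|U'\|_\infty$. Take $ky$ as the new variable and $\sigma(U-\re c)/\im c$ as the new profile. Then
\begin{equation}\label{e norm}
k=1,\qquad c=\ii\sigma,\qquad |U'|\le1 .
\end{equation}
The new value of $\|U'\|_\infty$ is the old value of $\sigma\|U'\|_\infty/(k\im c)$. So the inequalities and the `only if' statements of both theorems will follow once we show that (\ref{e norm}) forces $U$ to be the stated zigzag or layer, with $\|U'\|_\infty=1$.

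For $x\in\R$, write
\[
W(x)=x-\ii\sigma=|W(x)|e^{-\ii\theta(x)},\quad 0<\theta<\pi,\qquad
\frac1{W(x)}=a(x)+\ii b(x)=\frac{x+\ii\sigma}{x^2+\sigma^2}.
\]
Put $\psi=p/W(U)$ and $V=U'/W(U)\in L^\infty$. For $v=(\phi,\psi)$, equation (\ref{e Ray}) becomes
\begin{equation}\label{e sys}
\phi'=\psi+V\phi,\qquad \psi'=\phi-V\psi .
\end{equation}
Wronskians of this system are constant. At an end of type (D), $v$ is square integrable, and so $v\to0$ along a sequence tending to that end. If $(\phi,\psi)$ is a solution for $U$, then
\begin{equation}\label{e sym}
\bigl(\phi(-y),-\psi(-y)\bigr)\text{ is a solution for }U(-y),\quad\text{and}\quad
(\bar\phi,\bar\psi)\text{ for }-U .
\end{equation}
Direct differentiation gives the local form of an identity of Howard \cite{H61}:
\begin{equation}\label{e How}
\bigl(e^{-2\ii\theta(U)}\psi\bar\phi\bigr)'=e^{-2\ii\theta(U)}|v|^2 .
\end{equation}

For $v\neq0$, the quotient $q=\psi/\phi\in\widehat\C$ solves
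\begin{equation}\label{e Ric}
q'=1-q^2-2Vq .
\end{equation}
Conditions (W) and (L) mean $q=\infty$ and $q=0$, respectively. Away from these two values we write $q=\rho e^{-\ii\nu}$ and obtain
\begin{equation}\label{e polar}
\rho'=(1-\rho^2)\cos\nu-2U'a(U)\rho,\qquad
\nu'=2U'b(U)-(\rho+\rho^{-1})\sin\nu .
\end{equation}

\section{Proof of Theorem \ref{t E}}\label{s Eady}

In this section $\sigma=\sigma_E$.

\subsection{Circles generated by constant shear}

For $x>0$, define
\[
r=\frac1{\sinh2x},\qquad \zeta=\coth2x-\frac1W=\xi-\ii b,\qquad \ell=r-\xi=a-\tanh x ,
\]
and let $C(x)$ be the circle $|q-\zeta|=r$. For the profile $U(y)=y$, the function $z=q+1/W$ solves $z'=1-z^2$, so $(z-1)/(z+1)$ is proportional to $e^{-2y}$. In terms of $z$, the circle $C(x)$ is $|z-1|=e^{-2x}|z+1|$. Hence
\begin{equation}\label{e Cou}
\text{if $U'=1$, a solution that meets $C(U)$ stays on $C(U)$.}
\end{equation}

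The choice of $\sigma$ enters through the formula
\[
m:=|\zeta|^2-r^2=1-\frac{2x\coth2x-1}{x^2+\sigma^2}=\frac{\sigma^2-E(x)}{x^2+\sigma^2}.
\]
It shows that $0\le m<1$, and that $m=0$ only at $x_E$. Put $\tau=\sqrt m$. Since $|\tau+\ii r|=|\zeta|$ and $\im\zeta<0$, there is a unique $\Theta(x)\in(0,2\pi)$ such that
\begin{equation}\label{e Theta}
\zeta=e^{-\ii\Theta}(\tau+\ii r);\qquad\text{in particular,}\quad |\zeta|^2\sin\Theta=\xi r+b\tau .
\end{equation}
The line $e^{-\ii\Theta}\R$ touches $C(x)$ at $\tau e^{-\ii\Theta}$. The function $\Theta$ is continuous, and it is smooth for $x\ne x_E$. Multiplying the first equality in (\ref{e Theta}) by $\sinh2x$, we see that $\Theta$ extends smoothly to $x=0$ with $\Theta(0)=\pi/2$.

\begin{lem}\label{l Theta}
(i) $\Theta(x_E)=\pi$. For $x\neq x_E$, one has $0<\Theta<\pi$ and
\begin{equation}\label{e dTheta}
\Theta'=2b-(\tau+\tau^{-1})\sin\Theta .
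\end{equation}
(ii) The function $\ell$ has exactly one positive zero $x_1$, and $x_1>x_E$. On $(0,x_1)$, one has $\ell>0$ and $\Theta>\pi/2$. Moreover, $\Theta(x_1)=\pi/2$, and $b<1$ on $[x_1,\infty)$.\\
(iii) $\ell^2<1+b^2$ on $(0,x_1)$.
\end{lem}

\begin{proof}
\textbf{(i)} Let $x\ne x_E$. The function $|\rho e^{-\ii\nu}-\zeta(x)|^2-r(x)^2$ vanishes along the curve $(\rho,\nu)=(\tau(x),\Theta(x))$. By (\ref{e Cou}), it also vanishes along the solution with $U'=1$ through any point of this curve. At such a point its $\rho$-derivative is zero and its $\nu$-derivative is not. So the two curves have the same $d\nu/dx$ there, and (\ref{e polar}) gives (\ref{e dTheta}).

At $x_E$ we have $m=m'=0$. The solution with $U'=1$ that vanishes there has $q'=1$ and stays on the circles $|q|^2-2\re(q\bar\zeta)+m=0$. Differentiating, we get $\xi(x_E)=0$. Thus $\zeta=-\ii r$ and $\Theta=\pi$ at $x_E$.

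Suppose that $\Theta(x_0)\ge\pi$ for some $x_0\ne x_E$. By (\ref{e dTheta}), $\Theta'>0$ at every $x\neq x_E$ where $\Theta\ge\pi$. If $x_0<x_E$, this gives $\Theta(x_E)>\pi$, a contradiction. If $x_0>x_E$, it gives $\sin\Theta<0$ on $(x_0,\infty)$. This contradicts (\ref{e Theta}), because $\xi\to1$ as $x\to\infty$.

\textbf{(ii)} The sign of $\ell$ is that of $x\coth x-x^2-\sigma^2$. By (\ref{e pf}), this function strictly decreases to $-\infty$. Since $\ell(x_E)=r(x_E)>0$, the statements about $\ell$ follow. By (\ref{e Theta}), $\Theta=\pi/2$ means $\zeta=r-\ii\tau$, which is equivalent to $\ell=0$. Together with $\Theta(x_E)=\pi$, this proves the statements about $\Theta$. It also gives $b(x_1)=\tau(x_1)<1$, and $b$ is decreasing.

\textbf{(iii)} If $\xi\ge0$, then $\xi<r$ and $\ell^2\le r^2-\xi^2=b^2-m\le b^2$.

Let $\xi<0$. Since $\sin\Theta\ge0$, (\ref{e Theta}) yields
\[
0\le b^2\tau^2-\xi^2r^2=(\xi^2+b^2)(b^2-r^2),
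\]
so $b\ge r$. Next, $\sigma^2>1/12$ implies
\[
a\le\frac1{2\sigma}<\sqrt3\le\frac{3\tanh x+\coth x}{2}=\tanh x+\coth2x .
\]
Hence $\ell^2<\coth^22x=1+r^2\le1+b^2$.
\end{proof}

\subsection{Invariant regions}

For $0<x<x_1$, put $\delta=\Theta-\pi/2\in(0,\pi/2]$. Join $0$ to $\infty$ by a curve made of three consecutive parts:
\begin{itemize}
\item the \emph{segment} from $0$ to $\tau e^{-\ii\Theta}$;
\item the \emph{arc} $q=\zeta-re^{-\ii\beta}$ of $C(x)$, with $\beta$ decreasing from $\delta$ to $0$;
\item the \emph{half-line} $q=-\ell-\ii\eta$, $\eta\ge b$.
\end{itemize}
This curve lies in the closed third quadrant. On the arc, (\ref{e Theta}) gives
\begin{equation}\label{e h}
|q|^2=m+2rh,\qquad h:=r-\re(\zeta e^{\ii\beta})=r-r\cos(\delta-\beta)+\tau\sin(\delta-\beta)\ge0 .
\end{equation}
Here $dh/d\beta<0$ unless $q=0$. So $|q|$ increases along the whole curve, which therefore has the form $q=\rho e^{-\ii G(x,\rho)}$. On the three parts, $G$ equals
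\begin{equation}\label{e G}
\Theta(x),\qquad -\arg\zeta+\arccos\frac{\rho^2+m}{2\rho|\zeta|},\qquad \frac\pi2+\arcsin\frac{\ell}{\rho},
\end{equation}
respectively. The argument of the arccosine lies in $[0,1)$, since $dh/d\beta\ne0$ means that $0$, $q$, $\zeta$ are not collinear.

Extend $G$ to $\R\times(0,\infty)$ by
\[
G=\pi/2\ \text{ for } x=0 \text{ and for } x\ge x_1,\qquad G(-x,\rho)=\pi-G(x,\rho).
\]
Each expression in (\ref{e G}) extends smoothly to a neighborhood of the closure of its domain in $\R\times(0,\infty)$. At $x=0$ this holds because $\zeta\sinh2x$ is smooth and equals $1$ there. On these closures all three expressions equal $\pi/2$ for $x=0$ and for $x=x_1$. Thus $G$ is a continuous selection of finitely many smooth branches, and so it is locally Lipschitz.

For a solution $q=\rho e^{-\ii\nu}$ that avoids $0$ and $\infty$, introduce the phase
\[
\Phi=G(U,\rho)-\nu .
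\]
Two Lipschitz functions have equal derivatives a.e. on the set where they coincide. So we may differentiate $\Phi$ branch by branch, and (\ref{e polar}) gives
\begin{equation}\label{e Phi}
\Phi'=P\cos\Phi+\widetilde P\sin\Phi-U'S\qquad\text{a.e.}
\end{equation}
Here $\widetilde P$ is locally bounded, and
\[
P=(1-\rho^2)G_\rho\cos G+(\rho+\rho^{-1})\sin G,\qquad S=2b+2a\rho\,G_\rho-G_x
\]
are evaluated at $(U,\rho)$. On the set $\{U=0\}$ we have $U'=0$ a.e.; there we use the branch $G=\pi/2$ and put $S=0$.

\begin{lem}\label{l PS}
$P>0$ and $0\le S\le P$. If $|x|\ge x_1$, then $S<P$.
\end{lem}

\begin{proof}
The case $x=0$ is clear. The functions $P$ and $S$ are even in $x$, so let $x>0$. For $x\ge x_1$, we have $P=\rho+\rho^{-1}\ge2>2b=S$. On the segment, (\ref{e dTheta}) gives
\[
P=(\rho+\rho^{-1})\sin\Theta,\qquad S=(\tau+\tau^{-1})\sin\Theta ,
\]
and the claim follows from $0<\rho\le\tau<1$ and $\sin\Theta>0$.

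The arc and the half-line are given by equations $d(x,q)=0$, with $d=r-|q-\zeta|$ and $d=\re q+\ell$, respectively. On both of them $\partial_\nu d<0$. Let $d_0$ and $d_1$ be the derivatives of $d(U,q)$ along (\ref{e Ric}) for $U'=0$ and $U'=1$, taken at a point where $d=0$. Comparison with (\ref{e Phi}) at $\Phi=0$ shows that $(P,P-S)$ is a positive multiple of $(d_0,d_1)$. So it suffices to prove $0\le d_1<d_0$.

\emph{The half-line.} Here $d_0=\re(1-q^2)=1-\ell^2+\eta^2$. We also have $d=\re z-\tanh x$, where $z=q+1/W=\tanh x-\ii(\eta-b)$. The equation $z'=1-z^2$ gives $d_1=(\eta-b)^2$. By Lemma \ref{l Theta} (iii), $d_0>\eta^2-b^2\ge d_1$.

\emph{The arc.} Here $d_1=0$ by (\ref{e Cou}). Using $\zeta^2=2\xi\zeta-|\zeta|^2$, we find
\[
d_0=\re\bigl[e^{\ii\beta}(1-q^2)\bigr]=(1+m)\cos\beta+2\xi h .
\]
Since $q\ne0$, we have $\beta<\pi/2$. So $d_0>0$ if $\xi\ge0$.

Let $\xi<0$. Then $x\ne x_E$ and $\delta<\pi/2$. At the ends $\beta=\delta$ and $\beta=0$, the values of $d_0$ are $(1+m)\cos\delta$ and $1-\ell^2+b^2$, and both are positive. By (\ref{e h}), $d_0+2|\xi|r$ is a linear combination of $\cos\beta$ and $\sin\beta$. It is positive at both ends of an interval shorter than $\pi$, so it is positive, and hence concave, on that interval. Thus $d_0$ is concave on $[0,\delta]$, and $d_0>0$ there.
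\end{proof}

Define the closed sets
\[
\Omega(x)=\{\rho e^{-\ii\nu}:\rho>0,\ \sin(G(x,\rho)-\nu)\ge0\}\cup\{0,\infty\}\subset\widehat\C .
\]

\begin{prop}\label{p inv}
Let $|U'|\le1$, and let $q$ solve (\ref{e Ric}) on $[y_0,y_1]$.\\
(i) If $q(y_0)\in\Omega(U(y_0))$, then $q(y_1)\in\Omega(U(y_1))$.\\
(ii) If $q(y_1)\in-\Omega(U(y_1))$, then $q(y_0)\in-\Omega(U(y_0))$.
\end{prop}

\begin{proof}
Assume first that $q$ avoids $0$ and $\infty$. By (\ref{e Phi}) and Lemma \ref{l PS}, there is a constant $K$ such that
\[
(\sin\Phi)'\ge P\bigl(\cos^2\Phi-|\cos\Phi|\bigr)-|\widetilde P\sin\Phi|\ge-K|\sin\Phi|\qquad\text{a.e.}
\]
By Gronwall's inequality, $\sin\Phi$ cannot pass from a nonnegative value to a negative one.

The initial values of solutions that do meet $0$ or $\infty$ fill two Lipschitz curves in $\widehat\C$, parametrized by the meeting point. These curves have zero area. Since $\Omega(U(y_0))$ is the closure of its interior, the other initial values are dense in it. Now (i) follows by continuity, and (ii) follows from (i) and (\ref{e sym}).
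\end{proof}

\subsection{The inequality and the form of optimal profiles}

Let $v$ be an unstable mode normalized by (\ref{e norm}). If $I$ is a circle, we lift the problem to $\R$ and postpone it until Step 4.

\emph{Step 1. The mode lies on the boundary of $\Omega$.} We claim that
\begin{equation}\label{e bd}
q(y)\in\Omega(U(y))\cap\bigl(-\Omega(U(y))\bigr)\qquad\text{for all } y .
\end{equation}
If the left end is finite, then $q\in\{0,\infty\}$ there, and Proposition \ref{p inv} gives $q\in\Omega(U)$.

If it is infinite, take a solution $w$ independent of $v$. Since $v(y_n)\to0$ for some $y_n\to-\infty$ and the Wronskian is constant,
\begin{equation}\label{e sub}
|v(y_n)|/|w(y_n)|\to0 .
\end{equation}
So there are $\varepsilon_n\to0$ such that one component of $v+\varepsilon_nw$ vanishes at $y_n$. The quotient of this solution belongs to $\Omega(U(y))$ for $y\ge y_n$. In the limit, $q\in\Omega(U)$. The right end gives $q\in-\Omega(U)$ in the same way.

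\emph{Step 2. Zeros and poles of $q$.} Let $Z$ be the set of real $y$ in the closure of $I$ where $q\in\{0,\infty\}$. Near $y_0\in Z$, system (\ref{e sys}) shows that $q$ or $1/q$ equals $(y-y_0)(1+o(1))$. Hence $Z$ is discrete, and $\sin\nu\to0$ as $y\to y_0$. By (\ref{e bd}), $\sin\Phi=0$ outside $Z$. It follows that $\sin G(U,\rho)\to0$ as $y\to y_0$.

But $G\to\pi/2$ uniformly as $\rho\to\infty$. Also, by Lemma \ref{l Theta} (i), $\sin G$ is bounded away from zero for $(x,\rho)$ near $(x_0,0)$ unless $|x_0|=x_E$. We conclude that $q=0$ and $|U|=x_E$ on $Z$. In particular, there are no walls.

\emph{Step 3. Switching.} On each component $J$ of $I\setminus Z$, the phase $\Phi$ is a constant multiple of $\pi$. So $P\cos\Phi=U'S$ a.e. on $J$, and Lemma \ref{l PS} forces
\[
U'=\cos\Phi\in\{1,-1\},\qquad |U|\le x_1\qquad\text{on } J .
\]
Thus $J$ is bounded, and its ends belong to $Z$. On $J$, the profile runs linearly from one of the values $\pm x_E$ to the other. This means that $U$ is a zigzag of step $2x_E$ with $|U'|=1$.

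Place the origin at the midpoint of $J$. By (\ref{e sym}), $(\bar\phi(-y),-\bar\psi(-y))$ is a solution on $J$. Its second component vanishes at the ends of $J$, so it is a multiple of $v$. Comparison at $y=0$ shows that the factor has modulus one. Therefore $|v|$ takes the same value at all points of $Z$, which rules out (D). So both ends of $I$ are lids.

\emph{Step 4. The circle.} The monodromy matrix of (\ref{e sys}) has determinant $1$ and eigenvalue $1$. If it were the identity, a solution with $\phi(0)=0$ would be a mode on one period with two walls. This has just been excluded. So the matrix is a nontrivial Jordan block, and $w$ grows linearly in both directions. Then (\ref{e sub}) holds at both ends of $\R$. We obtain (\ref{e bd}), and Steps 2 and 3 again show that $U$ is a zigzag of step $2x_E$ with $|U'|=1$.

This proves (i) and the `only if' part of (ii).

\subsection{Attainment and sharpness}

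The following computation is standard for broken-line profiles, cf.~\cite{B81,DR04}. Let $L=2x_E$, and let $U$ be the zigzag with $U(jL)=(-1)^jx_E$. Take $k=1$ and $c=\ii s$ with $s>0$. Between the corners, $\phi''=\phi$. For the values $\phi_j=\phi(jL)$, continuity of $p$ means
\begin{equation}\label{e rec}
\phi_{j+1}+\phi_{j-1}=\begin{cases}2\kappa\phi_j,& j\text{ even},\\ 2\bar\kappa\phi_j,& j\text{ odd},\end{cases}
\qquad \kappa=\cosh L-\frac{\sinh L}{x_E-\ii s}\ne0 .
\end{equation}
One computes
\[
|\kappa|^2=1+\frac{s^2-\sigma_E^2}{x_E^2+s^2}\,\sinh^2L .
\]
Put $g_j=|\kappa|$ for even $j$ and $g_j=\kappa$ for odd $j$.

If $s=\sigma_E$, then $|\kappa|=1$ and $\phi_j=g_j$ solves (\ref{e rec}). The corresponding $\phi$ is $2L$-periodic and even about each corner, so $p$ vanishes at the corners. This completes the proof of (ii).

Now let $s=s_0<\sigma_E$. Then $|\kappa|=\cos\mu$ with $0<\mu<\pi/2$, and the solutions of (\ref{e rec}) are $g_j(c_1e^{\ii j\mu}+c_2e^{-\ii j\mu})$. We start from $\phi_1=1$ and one of two values of $\phi_0$. The value $\phi_0=0$ corresponds to a wall at $y=0$. The value $\phi_0=e^{-L}$ corresponds to (D), with $U$ continued linearly from $[0,L]$ to $-\infty$.

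The sequence $|\phi_j|$ is almost periodic, so it is not strictly increasing. Choose $n\ge1$ with $|\phi_{n+1}|\le|\phi_n|$. As $s\to\infty$, we have $\kappa\to\cosh L$, and therefore $|\phi_{n+1}|>|\phi_n|$ for large $s$. So $|\phi_{n+1}|=|\phi_n|$ for some $s\ge s_0$.

Fix this $s$. Keep $U$ to the left of $y_*=(n+\frac12)L$ and extend it oddly about $y_*$. By (\ref{e sym}), the function
\[
(\phi_{n+1}/\bar\phi_n)\,\bar\phi(2y_*-y)
\]
is a solution satisfying the boundary condition at the right end. It agrees with $\phi$ at $nL$ and $(n+1)L$, hence between these points, and hence everywhere. We have obtained a mode with growth rate $s\ge s_0$ and $\|U'\|_\infty=1$, either between two walls or on $\R$. A change of scale fits it into any given channel.

Finally, round off the corners without increasing $\|U'\|_\infty$. For $F=\phi/(U-c)$, equation (\ref{e Ray}) reads
\[
F'=p/(U-c)^2,\qquad p'=k^2(U-c)^2F ,
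\]
and does not contain $U'$. So the Wronskian of the solutions satisfying the left and right boundary conditions, which is analytic for $\im c>0$, converges locally uniformly as the rounding shrinks. By (i), its limit is not identically zero. Hurwitz's theorem completes the proof of (iii). \qed

\section{Proof of Theorem \ref{t R}: monotone profiles}\label{s mono}

In this section $\sigma=\sigma_R$. The theorem will follow from a statement about half of the flow.

\begin{prop}\label{p half}
Let $-\infty\le y_-<0$, $U(0)=0$, and $-1\le U'\le0$ on $(y_-,0)$. Let $v\ne0$ solve (\ref{e sys}) and satisfy (W) or (D) at $y_-$. Then $\re(\psi\bar\phi)(0)\ge0$. Equality holds if and only if $y_-=-\infty$ and $U(y)=\min\{|y|,x_R\}$.
\end{prop}

\subsection{A family of Hermitian forms}

We use two pairs of coordinates for $v$. The first is $A=\phi+\psi$, $B=\phi-\psi$, for which
\begin{equation}\label{e AB}
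A'=A+VB,\qquad B'=-B+VA,\qquad (A\bar B)'=V|B|^2+\bar V|A|^2 .
\end{equation}
The second depends on $x=U\ge0$:
\[
X=e^{x}\bigl(A-\phi/W(x)\bigr),\qquad Y=-e^{-x}\bigl(B+\phi/W(x)\bigr).
\]
When $U'=-1$, we have $\phi''=\phi$, $X=e^x(\phi'+\phi)$, and $Y=e^{-x}(\phi'-\phi)$. So in this case $X$ and $Y$ are constant.

The quotient $\om=X/Y$ is a M\"obius function of $q$. Its values at $q=1,\infty,-1$ are
\[
\om_1(x)=e^{2x}(1-2W),\qquad \om_\infty(x)=e^{2x},\qquad \om_{-1}(x)=\frac{e^{2x}}{1+2W}.
\]
By the definition of $\sigma_R$, we have $|\om_1|^2=e^{4x}\bigl((1-2x)^2+4\sigma^2\bigr)\ge1$, with equality only at $x_R$. Write $\om_*=\om_1(x_R)=e^{\ii\chi}$. From $e^{-4x_R}=1-2x_R$ we get
\begin{equation}\label{e chi}
\cos\chi=e^{-2x_R},\qquad \sin\chi=2\sigma e^{2x_R},\qquad \sigma\sin\chi=x_Re^{-2x_R}.
\end{equation}
For $j\in\{1,\infty,-1\}$, put
\[
\la_j(x)=\frac{|\om_j|^2-1}{|\om_j-\om_*|^2}=1+2\re\frac{\om_*}{\om_j-\om_*}.
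\]
This number labels the circle through $\om_j$ that touches the unit circle at $\om_*$. Part (i) of the next lemma is a nesting property akin to the Tait--Kneser theorem.

\begin{lem}\label{l la}
(i) $\la_1$ is real analytic on $[0,\infty)$, $0<\la_1<1$, and $\la_1'>0$ for $x\ne x_R$.\\
(ii) $\la_\infty(0)=0$, $\la_\infty'>0$ on $[0,x_R]$, and $\la_\infty\ge1$ on $[x_R,\infty)$.\\
(iii) On $[0,x_R]$, one has $\om_{-1}\ne\om_*$ and $\la_{-1}<\la_\infty$. For large $x$, $\la_{-1}>1$.
\end{lem}

\begin{proof}
\textbf{(i)} We have $\om_1'=-4e^{2x}W\ne0$. So the denominator of $\la_1$ has a zero of order exactly two at $x_R$, while the numerator vanishes at least to second order. Thus $\la_1$ is analytic.

By (\ref{e chi}), $\om_1'(x_R)=4\ii\sigma e^{4x_R}\om_*$. Hence $\la_1'(x)$ is a positive multiple of $-\im T$, where
\[
T=\frac{\om_1'(x)\,\om_1'(x_R)}{(\om_1(x)-\om_*)^2}.
\]
Put $t=(x-x_R)/2$ and $\hat x=(x+x_R)/2+t\coth2t-\frac12$. Integrating $\om_1'$, we get $\om_1(x)-\om_*=-4e^{x+x_R}W(\hat x)\sinh2t$. Therefore
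\[
T=\frac{W(x)W(x_R)}{W(\hat x)^2\sinh^22t},\qquad -\arg T=\theta(x)+\theta(x_R)-2\theta(\hat x).
\]
On $[0,\infty)$, the function $\theta$ is convex, strictly decreasing, and takes values in $(0,\pi/2]$. Since $\hat x>(x+x_R)/2$, we obtain $0<-\arg T<\pi$. So $\la_1'>0$. It remains to note that $\la_1(0)>0$ and $\la_1\to1$ as $x\to\infty$.

\textbf{(ii)} This follows from (\ref{e chi}) and the formulas
\[
\la_\infty=\frac{\sinh2x}{\cosh2x-\cos\chi},\qquad
\la_\infty'=\frac{2(1-\cosh2x\cos\chi)}{(\cosh2x-\cos\chi)^2}.
\]

\textbf{(iii)} Put $z=e^{-2x}\om_*$ and
\[
D=\frac{(1-z)^2}{2Wz}-(1-z).
\]
Then $\om_{-1}=\om_*$ exactly when $D=0$, and otherwise $\la_{-1}-\la_\infty=2\re(1/D)$. Since $(1-z)^2/(2z)=\cosh(2x-\ii\chi)-1$, (\ref{e chi}) gives
\[
\re\frac{(1-z)^2}{2Wz}=\frac{x}{|W|^2}\Bigl[e^{-2x_R}\Bigl(\cosh2x+x_R\frac{\sinh2x}{x}\Bigr)-1\Bigr].
\]
The bracket increases with $x$ and vanishes at $x_R$. As $\re(1-z)>0$, we get $\re D<0$ on $[0,x_R]$.

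As $x\to\infty$, we have $|\om_{-1}|\to\infty$ and $\arg\om_{-1}\to0$. Since $\cos\chi>0$, this gives $\la_{-1}>1$ for large $x$.
\end{proof}

Let $\la=\min\{\la_1,\la_\infty\}$. This function is locally Lipschitz, $\la(0)=0$, and $\la'>0$ except at finitely many points. Define the Hermitian forms
\begin{equation}\label{e Q}
Q_x(v)=|X|^2-|Y|^2-\la(x)|X-\om_*Y|^2=\alpha_+|A|^2-\alpha_-|B|^2+2\re(\gamma A\bar B).
\end{equation}
The second equality defines the coefficients $\alpha_\pm(x)$ and $\gamma(x)$. Each $Q_x$ is nondegenerate, since its determinant in the variables $X,Y$ is $-1$. Also,
\[
Q_0=4\re(\psi\bar\phi)=|A|^2-|B|^2 .
\]

For vectors with $q=j$, we have $Q_x=(\la_j-\la)|X-\om_*Y|^2$ (and $Q_x=0$ if $\om_j=\om_*$). Taking $j=\infty$, we see that $Q_x\ge0$ when $\phi=0$. Taking $j=1$, we see that $\alpha_+\ge0$, with equality whenever $\la=\la_1$. Taking $j=-1$, we see that $\alpha_-<0$ for large $x$. Since $\alpha_-(0)=1$, the function $\alpha_-$ has a least positive zero $x_2$. Write $\gamma_2=\gamma(x_2)$.

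\begin{lem}\label{l x2}
$Q_{x_2}=2\re(\gamma_2A\bar B)$, and $\re\bigl(\gamma_2e^{\pm\ii\theta(x)}\bigr)<0$ for all $x>x_2$.
\end{lem}

\begin{proof}
If $x_2\le x_R$, then $\la(x_2)=\la_{-1}(x_2)<\la_\infty(x_2)$ by Lemma \ref{l la} (iii). If $x_2>x_R$, then $\la(x_2)<1\le\la_\infty(x_2)$. In both cases $\la=\la_1$ near $x_2$. So the coefficients in (\ref{e Q}) are smooth there and $\alpha_+\equiv0$. This proves the first statement, and $\gamma_2\ne0$ by nondegeneracy.

Along any solution with $U'=-1$, the derivative of $Q_U(v)$ is $\la'|X-\om_*Y|^2\ge0$. We compute the same derivative at $U=x_2$ from (\ref{e AB}), for the data $(A,B)=(1,0)$ and $(A,B)=(0,1)$. With $V=-1/W(x_2)$, the results are
\[
2\re(\gamma_2\bar V)\ge0,\qquad \alpha_-'(x_2)+2\re(\gamma_2V)\ge0 .
\]
Since $\alpha_-'(x_2)\le0$, both numbers $\re(\gamma_2e^{\pm\ii\theta(x_2)})$ are nonpositive. They are not both zero, because $0<\theta(x_2)<\pi/2$. For $x>x_2$, each of $e^{\pm\ii\theta(x)}$ is a combination of $e^{\ii\theta(x_2)}$ and $e^{-\ii\theta(x_2)}$ with positive coefficients. The lemma follows.
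\end{proof}

\subsection{Monotonicity and the case of equality}

\begin{proof}[Proof of Proposition \ref{p half}]
Put $u=-U'\in[0,1]$, and consider the locally Lipschitz function
\[
H(y)=Q_{\min\{U(y),x_2\}}(v(y)).
\]
On $\{U<x_2\}$, its derivative is affine in $u$. For $u=0$, we have $A'=A$ and $B'=-B$. For $u=1$, we have $X'=Y'=0$. Hence
\begin{equation}\label{e H1}
H'=2(1-u)\bigl(\alpha_+|A|^2+\alpha_-|B|^2\bigr)+u\la'(U)|X-\om_*Y|^2\quad\text{a.e. on }\{U<x_2\}.
\end{equation}
On each level set of $U$ we have $u=0$ a.e., and the last term is read as zero there. So the finitely many exceptional points of $\la$ play no role. By (\ref{e AB}) and Lemma \ref{l x2},
\begin{equation}\label{e H2}
H'=-\frac{2u}{|W|}\Bigl(\re(\gamma_2e^{\ii\theta})|B|^2+\re(\gamma_2e^{-\ii\theta})|A|^2\Bigr)\quad\text{a.e. on }\{U\ge x_2\}.
\end{equation}

Thus $H$ is nondecreasing. At a wall, $H\ge0$. Under (D), $H\to0$ along a sequence tending to $-\infty$, since the coefficients of $Q_x$ are bounded on $[0,x_2]$. In both cases $H\ge0$ everywhere, and so $4\re(\psi\bar\phi)(0)=H(0)\ge0$.

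Let $y_-=-\infty$ and $U=\min\{|y|,x_R\}$. Then $q=1$ for $y\le-x_R$, so $\om=\om_*$ on $[-x_R,0]$. Hence $H(0)=0$.

Conversely, let $H(0)=0$. Then $H'=0$ a.e. By (\ref{e H2}) and Lemma \ref{l x2}, $u=0$ a.e. on $\{U>x_2\}$, so $U\le x_2$ everywhere. Applied to the example just given, this shows that $x_R\le x_2$.

At $y=0$ we have $|B|=|A|\ne0$. Let $(y_1,0]$ be the largest interval on which $U<x_R$ and $B\ne0$. On it $\alpha_->0$, so (\ref{e H1}) gives $u=1$ and $\om=\om_*$. In particular, $y_1$ is finite and $\om(y_1)=\om_*$. The point $y_1$ is not a wall, because $\om_\infty$ is real and $\om_*$ is not. So $U(y_1)=x_R$ or $q(y_1)=1$. Since $\om(y_1)=\om_*$, each of these equalities implies the other.

Multiply (\ref{e How}) by $e^{2\ii\theta(x_R)}$, integrate over $(y_-,y_1)$, and take imaginary parts. We obtain
\[
\int_{y_-}^{y_1}\sin\bigl(2\theta(x_R)-2\theta(U)\bigr)\,|v|^2\,dy=0 .
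\]
Here $U\ge x_R$, and the integrand is positive wherever $U>x_R$. So $U=x_R$ on $(y_-,y_1]$. Then $q=1$ on this interval, which excludes a wall at $y_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t R}]
Let a mode be normalized by (\ref{e norm}). By (\ref{e sym}), we may assume that $U$ is nonincreasing. Integration of (\ref{e How}) gives $\int_I\sin2\theta(U)\,|v|^2dy=0$. Since $\sin2\theta(x)$ has the sign of $x$, the profile vanishes at an interior point of $I$. We take this point as the origin.

Proposition \ref{p half} gives $\re(\psi\bar\phi)(0)\ge0$. Applied to the profile $-U(-y)$ and the solution $(\bar\phi(-y),-\bar\psi(-y))$, it gives the opposite inequality. So both halves are cases of equality, and $U$ is a Rayleigh layer of width $2x_R$ with $\|U'\|_\infty=1$.

Conversely, for this layer the solution decaying at $-\infty$ has $\re(\psi\bar\phi)(0)=0$. This says that it is proportional to its reflection $(\bar\phi(-y),-\bar\psi(-y))$, which decays at $+\infty$. So it is an unstable mode with growth rate $\sigma_R$.
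\end{proof}

\end{document}
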